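\documentclass[leqno,11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmI}{Theorem}
\newtheorem{questionI}[thmI]{Question}
\theoremstyle{definition}
\newtheorem{definitionI}[thmI]{Definition}
\newtheorem{remarkI}[thmI]{Remark}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}

\title[Optimal Transport And Zoll Spheres]{Optimal Transport And The Connectedness Problem For Zoll Spheres}
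\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use optimal transport with logarithmic cost to attach a Zoll metric to every smooth positive probability density on the Riemann sphere. The resulting metrics are exactly those given by the global twistor construction of LeBrun-Mason from Lagrangian docile surfaces in $\CP^2$. We deduce that the space of these surfaces is contractible, and that each of the corresponding metrics can be deformed to a round metric through Zoll metrics, keeping all of its isometries. This solves the connectedness problem for Zoll spheres within the docile class, with no assumption of symmetry, pinching or closeness to the round metric. We do not solve the problem for Zoll metrics outside this class.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

In 1903, Zoll \cite{zoll} discovered that the round sphere is not the only smooth sphere on which every geodesic closes up. His examples began a long search for a classification, surveyed in the book of Besse \cite{besse}. Here a smooth Riemannian metric
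\[
g \qquad\text{on the 2-sphere } S^2
\]
is called \emph{Zoll} if all of its geodesics are closed with the same least period. The geodesics are then simple by Gromoll-Grove \cite{gg}. The most basic question about the space of these metrics is still open.

\begin{questionI}[Connectedness] \label{qu:connected} Can every Zoll metric on $S^2$ be joined to a round metric by a path of Zoll metrics?
\end{questionI}

The answer is known to be positive in two situations. Zoll metrics of revolution are parametrized by a convex set of odd functions \cite[Ch. 4]{besse}. Zoll metrics close to the round one were constructed by Guillemin \cite{guillemin} and described by LeBrun-Mason \cite{lm1}. There are also positive results in more flexible settings. Sabourau \cite{sabourau} deformed every reversible Zoll Finsler metric on $\RP^2$ to the round one, and Abbondandolo-Bramham-Hryniewicz-Salom\~ao \cite{abhs} showed that the geodesic flow of a Zoll sphere is conjugate to that of a round sphere. Neither argument produces a path of Riemannian metrics.

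\vspace{3pt}

A construction of Riemannian Zoll spheres that needs neither symmetry nor smallness was given by LeBrun-Mason in \cite{lm2}. Fix a smooth conic $Q \subset \CP^2$.

\begin{definitionI}[Docile, \cite{lm2}] \label{def:docile} A closed connected embedded surface $N \subset \CP^2$ is \emph{docile} if it is totally real, disjoint from $Q$, and transverse to every tangent line of $Q$.
\end{definitionI}

\noindent The complement of $Q$ carries a natural symplectic form, defined up to sign, which we recall in Section \ref{subsec:docile}. LeBrun-Mason proved that the holomorphic disks bounded by a Lagrangian docile surface determine a Zoll metric, up to scale. We call a Zoll metric \emph{docile} if it is isometric to a metric obtained in this way. Docility is an open condition on $N$, and the class includes the Zoll metrics near the round one.

\vspace{3pt}

To deform a docile metric, one must move $N$ while keeping it both docile and Lagrangian. Each condition can be handled separately. Docile surfaces correspond to free involutions of $S^2$, and these are all isotopic. On the symplectic side one has unknottedness theorems for Lagrangian spheres, such as that of Hind \cite{hind}. However, the first kind of isotopy ignores the symplectic form, and the second gives no control on tangent planes.

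\vspace{3pt}

In this paper, we produce isotopies that satisfy both conditions. This answers Question \ref{qu:connected} for every docile Zoll metric.

\subsection{From Densities To Zoll Metrics} We first describe the construction, which is carried out in Sections \ref{sec:transport}-\ref{sec:construction}. Identify $\CP^1$ with the unit sphere $S^2 \subset \R^3$, and let $\cD$ be the convex set of smooth positive area forms on $S^2$ of total area one. We refer to its elements as \emph{densities} and also regard them as measures.

\vspace{3pt}

Given $\mu$ in $\cD$, we transport $\mu$ to \emph{itself} while minimizing the repulsive cost
\[
c(x,y) = -\log|x-y|.
\]
The optimal map is a smooth involution $\phi_\mu$ without fixed points. For each $x$ in $S^2$ there is then a distinguished holomorphic map $f_x$ from the closed unit disk $\DD$ to $\CP^1$, unique up to a rotation of $\DD$, that satisfies
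\[
f_x(0) = x \qquad\text{and}\qquad f_x(-\zeta) = \phi_\mu(f_x(\zeta)) \quad\text{for } |\zeta| = 1.
\]
See Definition \ref{def:disk} for the precise conditions. We let $g_\mu$ be the conformal metric in which all of the vectors $f_x'(0)$ have length two.

\begin{thmI}[Parametrization] \label{thm:intro_param} For every density $\mu$, the metric $g_\mu$ is a docile Zoll metric whose geodesics have length $2\pi$. Up to isometry and scale, every docile Zoll metric has this form. The assignment $\mu \mapsto g_\mu$ commutes with conformal maps of $S^2$ and sends smooth paths to smooth paths.
\end{thmI}

\begin{remarkI}[Related Work] The cost $c$ comes from the reflector antenna problem, where it was found by Wang \cite{wang2} and Glimm-Oliker \cite{go}. We rely on the regularity theory of Wang \cite{wang1}, Guan-Wang \cite{gw} and Loeper \cite{loeper}. Kim-McCann \cite{km} observed that the graph of an optimal map is Lagrangian for a symplectic form built from the cost. Symmetric transport problems and their relation to involutions appear in \cite{cfk,gm}. The holomorphic disks are those of LeBrun-Mason \cite{lm1,lm2}. The new step is to identify their Lagrangian docile surfaces with the solutions of the symmetric reflector problem.
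\end{remarkI}

\subsection{Applications To Deformations Of Zoll Metrics} Since densities can be interpolated linearly, the parametrization has direct topological consequences. These are proved in Section \ref{sec:applications}. The first concerns the twistor data.

\begin{thmI}[Contractibility] \label{thm:intro_contractible} The space of Lagrangian docile surfaces in $\CP^2$ is contractible in the $C^\infty$-topology.
\end{thmI}

\noindent The second is our answer to Question \ref{qu:connected} in the docile case.

\begin{thmI}[Docile Connectedness] \label{thm:intro_connected} Let $g$ be a docile Zoll metric on $S^2$. Then there is a smooth path of docile Zoll metrics $g_t$ from a round metric $g_0$ to $g_1 = g$. Each $g_t$ is conformal to $g$, has the same geodesic length as $g$, and is invariant under the full isometry group of $g$.
\end{thmI}

\noindent Theorem \ref{thm:intro_connected} is not a perturbative statement. Indeed, docility imposes no curvature bound in either direction.

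\begin{thmI}[Unbounded Curvature] \label{thm:intro_curvature} For every $\kappa \in \R$, there is a docile Zoll metric with geodesics of length $2\pi$ whose Gauss curvature equals $\kappa$ at some point.
\end{thmI}

\subsection{Questions On Non-Docile Metrics} Our results fall short of a complete answer to Question \ref{qu:connected}. By \cite{lm1}, an arbitrary Zoll sphere determines a totally real Lagrangian projective plane in $\CP^2 - Q$. Transversality to the tangent lines of $Q$ is an additional hypothesis, and we use it to write this surface as the graph of a map. In view of Theorem \ref{thm:intro_connected}, Question \ref{qu:connected} is equivalent to the following one.

\begin{questionI}[Reduction] Can every Zoll metric on $S^2$ be deformed through Zoll metrics to a docile one?
\end{questionI}

\subsection*{Outline} Section \ref{sec:transport} treats the transport problem, and Section \ref{sec:twistor} collects the facts that we need about docile surfaces and their disks. The metric is constructed in Section \ref{sec:construction}. The theorems above are proved in Section \ref{sec:applications}.

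\section{Optimal Transport} \label{sec:transport}

This section develops the transport problem for the cost $c$. We quote the existence of smooth solutions and prove the remaining statements.

\subsection{The Logarithmic Cost} Let $\Delta \subset \CP^1 \times \CP^1$ be the diagonal, let $A$ be its complement, and let $\tau$ be the map that swaps the factors. In affine coordinates, set
\[
\Theta = \frac{dz \wedge dw}{(z-w)^2}.
\]
This form is invariant under the diagonal action of the M\"obius group, which is transitive on $A$. Hence it extends to a nowhere vanishing holomorphic 2-form on $A$. Note that $\tau^*\Theta = -\Theta$.

\vspace{3pt}

Write $\alpha = d_xc$ for the 1-form on $A$ obtained by differentiating $c$ in its first variable.

\begin{lemma}[Primitive] \label{lem:primitive} The form $\alpha$ satisfies $d\alpha = \Re\Theta$.
\end{lemma}

\begin{proof} In stereographic coordinates we have
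\[
c(z,w) = -\log|z-w| + \tfrac12\log(1+|z|^2) + \tfrac12\log(1+|w|^2) - \log 2.
\]
Thus $\alpha$ differs from $-\Re\big(dz/(z-w)\big)$ by a closed form. The exterior derivative of $-dz/(z-w)$ is $\Theta$.
\end{proof}

\begin{lemma}[Twist] \label{lem:twist} The map $(x,y) \mapsto (x,d_xc(x,y))$ is a diffeomorphism $A \to T^*S^2$.
\end{lemma}

\begin{proof} The round gradient of $c(\cdot,y)$ at $x$ is
\[
\frac12 \cdot \frac{y - \langle x,y\rangle x}{1 - \langle x,y\rangle}.
\]
As a function of $y$, this is one half of the stereographic projection from $S^2 - \{x\}$ to the plane $x^\perp = T_xS^2$.
\end{proof}

\subsection{Lagrangian Maps} By Lemma \ref{lem:twist}, a $C^2$ function $u$ on $S^2$ determines a $C^1$ map $T_u:S^2 \to S^2$ without fixed points, through the equation
\begin{equation} \label{eq:Tu}
d_xc(x,T_u(x)) + du(x) = 0.
\end{equation}
The map $T_0$ is the antipodal map. Scaling $u$ shows that every $T_u$ has degree $-1$.

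\begin{definition}[Lagrangian Map] A smooth diffeomorphism of $S^2$ is \emph{Lagrangian} if it has no fixed points and $\Re\Theta$ vanishes on its graph. We write $\cL$ for the space of Lagrangian involutions, with the $C^\infty$-topology.
\end{definition}

\begin{lemma}[Potentials] \label{lem:potential} A smooth diffeomorphism $T$ is Lagrangian if and only if $T = T_u$ for some smooth function $u$.
\end{lemma}

\begin{proof} Suppose that $T$ has no fixed points. By Lemma \ref{lem:primitive}, it is Lagrangian if and only if the 1-form $d_xc(x,T(x))$ on $S^2$ is closed. Every closed 1-form on $S^2$ is exact.
\end{proof}

Being Lagrangian is a first order condition. The next lemma shows that it already forces a global minimizing property.

\begin{lemma}[Automatic Optimality] \label{lem:optimal} Let $u$ be a $C^2$ function such that $T = T_u$ is a bijection. Then for each $y$ in $S^2$, the function
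\[
x \mapsto c(x,y) + u(x) \qquad\text{on } S^2 - \{y\}
\]
has a unique minimum, located at $T^{-1}(y)$.
\end{lemma}

\begin{proof} The function tends to $+\infty$ as $x \to y$, so it attains a minimum. By (\ref{eq:Tu}) and Lemma \ref{lem:twist}, a point $x$ is critical if and only if $T(x) = y$. There is exactly one such point.
\end{proof}

\begin{lemma}[Uniqueness] \label{lem:unique} Let $u$ and $u'$ be $C^2$ functions such that $T = T_u$ and $T' = T_{u'}$ are bijections. If $T_*\mu = T'_*\mu$ as measures for some density $\mu$, then $T = T'$.
\end{lemma}

\begin{proof} Let $m(y) = c(T^{-1}y,y) + u(T^{-1}y)$. By Lemma \ref{lem:optimal},
\[
\int c(x,T'x)\,d\mu \ge \int \big(m(T'x) - u(x)\big)d\mu = \int \big(m(Tx) - u(x)\big)d\mu = \int c(x,Tx)\,d\mu.
\]
Since $\mu$ is positive and the maps are continuous, equality holds only if $T' = T$. Exchanging the roles of the two maps gives the opposite inequality.
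\end{proof}

\subsection{Self-Transport} The analytic input that we need is the following theorem. It is the smooth case of the regularity theorem for the reflector antenna cost in \cite{loeper}. See also \cite{wang1,gw,wang2}.

\begin{thm}[Reflector Regularity] \label{thm:regularity} For any $\mu$ and $\nu$ in $\cD$, there is a smooth function $u$ on $S^2$ such that $T_u$ is a diffeomorphism and $(T_u)_*\mu = \nu$ as measures.
\end{thm}

\noindent The cited results give a smooth solution of the Monge-Amp\`ere equation prescribing the Jacobian of $T_u$. This Jacobian does not vanish, so $T_u$ is a covering map of $S^2$ and therefore a diffeomorphism.

\begin{prop}[Self-Transport] \label{prop:self} Each density $\mu$ is preserved, as a measure, by a unique Lagrangian diffeomorphism $\phi_\mu$. Moreover, the following hold.
\begin{itemize}
\item[(a)] The map $\phi_\mu$ is an involution.
\item[(b)] If $h$ is a conformal diffeomorphism of $S^2$, of either orientation, then $\phi_{h_*\mu} = h\phi_\mu h^{-1}$.
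\item[(c)] The map $\cD \to \cL$ given by $\mu \mapsto \phi_\mu$ is continuous and sends smooth paths to smooth paths.
\end{itemize}
\end{prop}

\begin{proof} Existence and uniqueness follow from Theorem \ref{thm:regularity} and Lemmas \ref{lem:potential} and \ref{lem:unique}. The graph of $\phi_\mu^{-1}$ is the image of the graph of $\phi_\mu$ under $\tau$. Since $\tau^*\Theta = -\Theta$, the inverse is another Lagrangian diffeomorphism preserving $\mu$, and uniqueness gives (a). The diagonal action of a conformal map sends $\Theta$ to $\Theta$ or $\bar\Theta$, and so it preserves $\Re\Theta$. Uniqueness then gives (b).

\vspace{3pt}

For (c), fix an integer $k \ge 0$ and $\delta \in (0,1)$. Consider the map
\[
\mathcal{F}(u,\mu) = T_u^*\mu + \mu.
\]
Here $u$ ranges over $C^{k+2,\delta}$ functions modulo constants, and $\mu$ ranges over positive $C^{k+3}$ area forms of total area one. Since $T_u$ has degree $-1$, this is a $C^1$ map to the Banach space of $C^{k,\delta}$ 2-forms with integral zero. If $T_u$ is a diffeomorphism, then it preserves the measure $\mu$ exactly when $\mathcal{F}(u,\mu) = 0$.

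\vspace{3pt}

We linearize at a smooth solution $T = T_u = \phi_\mu$. Let $W_x$ be the Hessian of the function $c(\cdot,T(x)) + u$ at its critical point $x$. Let $c_{xy}$ be the derivative of $d_xc$ in the second variable, which is invertible by Lemma \ref{lem:twist}. Differentiating (\ref{eq:Tu}) in $x$ gives
\[
W + c_{xy} \circ dT = 0.
\]
Thus $W$ is non-degenerate, and so it is positive definite by Lemma \ref{lem:optimal}. If we vary $u$ in the direction $v$, then (\ref{eq:Tu}) gives $c_{xy}(\dot T) + dv = 0$. Therefore
\[
\dot T = dT(\xi) \qquad\text{where}\qquad \xi = W^{-1}dv.
\]
It follows that the derivative of $\mathcal{F}$ in its first variable is
\[
v \mapsto L_\xi(T^*\mu) = -\operatorname{div}_\mu(W^{-1}dv)\cdot\mu.
\]
This is an elliptic operator in divergence form. It is an isomorphism from $C^{k+2,\delta}$ functions modulo constants to $C^{k,\delta}$ 2-forms with integral zero.

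\vspace{3pt}

The implicit function theorem now gives a solution $u'$ for each nearby density $\mu'$, depending continuously on $\mu'$. The map $T_{u'}$ is $C^1$-close to $T$, so it is a diffeomorphism. For smooth $\mu'$ it equals $\phi_{\mu'}$ by Lemma \ref{lem:unique}. Since $k$ was arbitrary, this proves continuity. If $\mu_t$ is a smooth path, then $(u,t) \mapsto \mathcal{F}(u,\mu_t)$ is a smooth map for each $k$, and the same argument shows that $\phi_{\mu_t}$ is a smooth path.
\end{proof}

Every Lagrangian involution is obtained in this way, because an involution always has an invariant density. Let $\sigma$ denote the round density.

\begin{lemma}[Section] \label{lem:section} For $\phi$ in $\cL$, let $s(\phi)$ be the density given by the measure $\frac12(\sigma + \phi_*\sigma)$. Then $s:\cL \to \cD$ is continuous and
\[
\phi_{s(\phi)} = \phi.
\]
In particular, $\phi$ is joined to the antipodal map $\phi_\sigma$ by a smooth path in $\cL$.
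\end{lemma}

\begin{proof} Continuity is clear. Since $\phi^2$ is the identity, $\phi$ preserves $s(\phi)$, and the formula follows from uniqueness in Proposition \ref{prop:self}. For the last claim, apply Proposition \ref{prop:self}(c) to the segment from $\sigma$ to $s(\phi)$.
\end{proof}

\section{Twistor Geometry} \label{sec:twistor}

We now recall the relevant part of the work of LeBrun-Mason \cite{lm2} and restate it in terms of involutions.

\subsection{Docile Surfaces} \label{subsec:docile} Regard $\CP^2$ as the space of unordered pairs of points in $\CP^1$. The quotient map
\[
\Pi:\CP^1 \times \CP^1 \to \CP^2
\]
is a double cover with deck transformation $\tau$, branched over the conic $Q = \Pi(\Delta)$. The tangent lines of $Q$ are the images of the fibers of either projection. In affine coordinates, $(z-w)^2$ descends to a local defining function for $Q$.

\vspace{3pt}

The form $\Re\Theta$ descends up to sign to a symplectic form on $\CP^2 - Q$, and this is the form meant by the word \emph{Lagrangian}. It agrees up to a real factor with the form used in \cite{lm1,lm2}. Indeed, that form is the imaginary part of a M\"obius invariant holomorphic 2-form that is real on the standard $\RP^2$. Any invariant holomorphic 2-form on $A$ is a constant multiple of $\Theta$. The standard $\RP^2$ is covered by the graph of the antipodal map $w = -1/\bar z$, on which
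\begin{equation} \label{eq:theta_round}
\Theta = \frac{dz \wedge d\bar z}{(1+|z|^2)^2}
\end{equation}
is purely imaginary. So the constant is purely imaginary.

\vspace{3pt}

The following description of docile surfaces is from \cite{lm2}. We include the short proof.

\begin{lemma}[Docile Surfaces Are Graphs] \label{lem:graph} The assignment
\[
\phi \mapsto N_\phi = \Pi(\operatorname{graph}\phi)
\]
is a bijection from smooth involutions of $S^2$ without fixed points to docile surfaces. It identifies $\cL$ with the space of Lagrangian docile surfaces.
\end{lemma}

\begin{proof} Let $N$ be docile. Then $\Pi^{-1}(N)$ is a closed surface in $A$ on which both projections are local diffeomorphisms. Each component is therefore the graph of a diffeomorphism of $S^2$ without fixed points, which must have degree $-1$. Two such graphs have intersection number $\pm 2$ and cannot be disjoint. Thus $\Pi^{-1}(N)$ is a single graph. It is $\tau$-invariant, so it is the graph of an involution.

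\vspace{3pt}

Conversely, an involution without fixed points reverses orientation, so its differential is nowhere complex linear. Its graph is therefore totally real. The graph is also disjoint from $\Delta$ and transverse to the fibers of both projections, so $N_\phi$ is docile. The last claim follows from the definitions.
\end{proof}

\subsection{Holomorphic Disks} We use the following results of LeBrun-Mason.

\begin{thm}[LeBrun-Mason, \cite{lm2}] \label{thm:LM} Let $N \subset \CP^2$ be a docile surface.
\begin{itemize}
\item[(a)] The group $H_2(\CP^2,N;\Z)$ is infinite cyclic, generated by a class whose intersection number with $Q$ is one. The holomorphic disks in this class are smoothly embedded, and their interiors foliate $\CP^2 - N$. In particular, these disks are parametrized by the points of $Q$.
\item[(b)] For $y$ in $N$, consider the set of points of $Q$ whose disks contain $y$. These sets are the geodesics of a Zoll projective structure on $Q$. If $N$ is Lagrangian, then they are the geodesics of a Riemannian metric in the conformal class of $Q$.
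\end{itemize}
\end{thm}

\noindent Two conformal metrics with the same unparametrized geodesics differ by a constant factor, so (b) determines the docile Zoll metric of $N$ up to scale. Part (b) serves only to identify the metric of Section \ref{sec:construction} with this one.

\vspace{3pt}

It is convenient to lift the disks to the branched cover.

\begin{definition}[$\phi$-Disk] \label{def:disk} Let $\phi$ be in $\cL$. A \emph{$\phi$-disk centered at $x$} is a smooth map $f:\DD \to \CP^1$, holomorphic in the interior, such that $f(0) = x$, $f'(0) \neq 0$ and
\[
f(-\zeta) \neq f(\zeta) \quad\text{for } \zeta \neq 0, \qquad\qquad f(-\zeta) = \phi(f(\zeta)) \quad\text{for } |\zeta| = 1.
\]
\end{definition}

\begin{lemma}[Existence Of Disks] \label{lem:disks} For each $\phi$ in $\cL$ and $x$ in $S^2$, there is a $\phi$-disk centered at $x$. It is unique up to precomposition with a rotation of $\DD$.
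\end{lemma}

\begin{proof} A $\phi$-disk $f$ determines a holomorphic disk $b$ with boundary on $N_\phi$ by
\[
b(\zeta^2) = \Pi(f(\zeta),f(-\zeta)).
\]
This disk meets $Q$ only at $b(0) = \Pi(x,x)$. The intersection is transverse because $(f(\zeta)-f(-\zeta))^2$ has a simple zero as a function of $\zeta^2$. Hence $b$ is one of the disks in Theorem \ref{thm:LM}(a).

\vspace{3pt}

Conversely, any such disk meets $Q$ once and transversely, by positivity of intersections. Parametrize it by a map $b$ with $b(0)$ in $Q$. The defining function of $Q$ vanishes to order two along $b(\zeta^2)$, so this map lifts through $\Pi$. The square root of the defining function is odd in $\zeta$. The lift therefore intertwines $\zeta \mapsto -\zeta$ with $\tau$, and its first component is a $\phi$-disk. The choices of parametrization and lift change $f$ only by a rotation. The lemma now follows from Theorem \ref{thm:LM}(a).
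\end{proof}

\begin{lemma}[Smooth Dependence] \label{lem:smooth} Let $\phi_t$ be a smooth path in $\cL$. Near any point $(t_0,x_0)$, one can choose $\phi_t$-disks $f_{t,x}$ centered at $x$ such that $f_{t,x}(\zeta)$ is smooth in $(t,x,\zeta)$.
\end{lemma}

\begin{proof} For the standard $\RP^2$, the disks of Theorem \ref{thm:LM}(a) are halves of projective lines and have Maslov index three. By Lemma \ref{lem:section}, each $N_{\phi_t}$ is isotopic to $\RP^2$ through docile surfaces, so its disks have Maslov index three as well. They are embedded, so their normal bundles have Maslov index one.

\vspace{3pt}

A linear Cauchy-Riemann problem on a line bundle over $\DD$ with Maslov index one is surjective and has a kernel of real dimension two. Moreover, non-zero elements of the kernel have no interior zeros, since an interior zero would contribute at least two to the index (see \cite{hls} and \cite[App. C]{ms}). By the implicit function theorem, the nearby pairs consisting of a parameter $t$ and a disk with boundary on $N_{\phi_t}$ form a smooth 3-dimensional family that submerses onto the $t$-axis.

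\vspace{3pt}

At the point where a disk meets $Q$, its normal space is identified with the tangent space of $Q$. Evaluation of the kernel at this point is injective, and hence an isomorphism. Thus $(t,x)$ is a system of local coordinates on the family. We parametrize the disks smoothly so that the origin maps to $Q$, and lift them as in Lemma \ref{lem:disks}.
\end{proof}

\section{The Zoll Metric Of An Involution} \label{sec:construction}

In this section, we give a formula for the Zoll metric of a Lagrangian docile surface. The formula shows that the metric varies smoothly with the surface, and it lets us recover the surface from the metric.

\subsection{Statement Of Metric Formula} Let $\phi$ be in $\cL$. By Lemmas \ref{lem:disks} and \ref{lem:smooth}, the vectors $f'(0)$ of all $\phi$-disks form a smooth bundle of round circles
\[
B \subset TS^2.
\]
Let $g_\phi$ be the conformal metric for which $B$ consists of the vectors of length two. In a holomorphic coordinate $x$, with $f_x$ a $\phi$-disk centered at $x$, we have
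\begin{equation} \label{eq:metric}
g_\phi = \frac{4\,|dx|^2}{|f_x'(0)|^2}.
\end{equation}
If $\phi$ is the antipodal map, then $f_x(\zeta) = (x+\zeta)/(1-\bar x\zeta)$ and $g_\phi$ is the round metric of curvature one.

\begin{thm}[Metric Formula] \label{thm:metric} For every $\phi$ in $\cL$, the metric $g_\phi$ is Zoll with geodesics of length $2\pi$, and it is the docile Zoll metric of $N_\phi$. Moreover, the assignment $\phi \mapsto g_\phi$ is injective, commutes with conformal maps, and sends smooth paths to smooth paths.
\end{thm}

\subsection{Construction Of The Geodesic Fibration} Fix $\phi$ in $\cL$. We identify the graph of $\phi$ with $S^2$ by the first projection, and write
\[
\Theta|_{\operatorname{graph}\phi} = i\omega.
\]
The form $\omega$ is real since the graph is Lagrangian, and it vanishes nowhere since the graph is totally real. The identity $\tau^*\Theta = -\Theta$ gives $\phi^*\omega = -\omega$. The graph is homotopic in $A$ to the graph of the antipodal map, so (\ref{eq:theta_round}) implies that
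\begin{equation} \label{eq:total_area}
\Big|\int_{S^2}\omega\Big| = 2\pi.
\end{equation}

For $v$ in $B$, let $f^v$ be the unique $\phi$-disk whose derivative at the origin is $v$. Define
\[
\ev:B \to S^2 \qquad\text{by}\qquad \ev(v) = f^v(1).
\]
This map is smooth, and the boundary condition on the disks says that
\begin{equation} \label{eq:ev}
\ev(-v) = \phi(\ev(v)).
\end{equation}
Finally, the complex 1-form $dx/v$ on $B$ does not depend on the holomorphic coordinate. We split it into real and imaginary parts.
\[
dx/v = \beta + i\lambda
\]
The bundle $B$ is the unit tangent bundle of $g_\phi/4$, and $\lambda$ is the pullback of the standard contact form under $v \mapsto iv$. The Reeb orbits of $\lambda$ are thus the unit speed geodesics of $g_\phi/4$, lifted so that their velocity is $iv$.

\begin{lemma}[Pullback] \label{lem:pullback} The map $\ev$ satisfies $\ev^*\omega = -d\lambda$.
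\end{lemma}

\begin{proof} Let $V$ be the vector field on $B$ generating the rotations $v \mapsto e^{i\theta}v$. We first show that
\begin{equation} \label{eq:contraction}
\iota_V\ev^*\omega = \beta.
\end{equation}
Choose a smooth family of $\phi$-disks $f_x$ over a coordinate patch, and set
\[
a(x) = f_x'(0), \qquad z(x,\zeta) = f_x(\zeta), \qquad w(x,\zeta) = f_x(-\zeta).
\]
The formula $v = a\zeta$ with $|\zeta| = 1$ trivializes $B$, and $\ev = z$ in this trivialization. Fix a point $x$ and a real tangent vector $\xi$ at $x$, which we identify with the complex number $dx(\xi)$. Consider the function
\[
P(\zeta) = \zeta \cdot \frac{\partial_\zeta z \cdot \partial_\xi w - \partial_\zeta w \cdot \partial_\xi z}{(z-w)^2}.
\]
It is obtained by evaluating the pullback of $\Theta$ under $(z,w)$ on $\zeta\partial_\zeta$ and $\xi$. The pair $(z,w)$ lies in $A$ for $\zeta \neq 0$, so $P$ is holomorphic on the punctured disk and continuous up to the boundary. It is odd because $\tau^*\Theta = -\Theta$. The expansions $z = x + a\zeta + O(\zeta^2)$ and $w = x - a\zeta + O(\zeta^2)$ then give
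\[
P(\zeta) = \frac{\xi}{2a\zeta} + O(\zeta).
\]
On the unit circle, $V$ acts on $z$ and $w$ as $i\zeta\partial_\zeta$. Hence $P = \ev^*\omega(V,\xi)$ there, and in particular $P$ is real. The function
\[
P(\zeta) - \frac{\xi}{2a\zeta} - \frac{\bar\xi\,\zeta}{2\bar a}
\]
is therefore holomorphic on the disk, real on the boundary, and zero at the origin. It must vanish identically. Thus $\ev^*\omega(V,\xi) = \Re(\xi/v)$. Both sides of (\ref{eq:contraction}) vanish on $V$, so this proves (\ref{eq:contraction}).

\vspace{3pt}

Next, $L_V(dx/v) = -i\,dx/v$ and $\lambda(V) = 0$, so $\iota_Vd\lambda = -\beta$. The closed form
\[
\eta = \ev^*\omega + d\lambda
\]
thus satisfies $\iota_V\eta = 0$. By Cartan's formula it is invariant under all fiberwise rotations, including $v \mapsto -v$. On the other hand, this rotation negates $\lambda$, and it negates $\ev^*\omega$ by (\ref{eq:ev}). Therefore $\eta = -\eta$, and $\eta$ vanishes.
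\end{proof}

\begin{lemma}[Zoll Property] \label{lem:zoll} The fibers of $\ev$ are exactly the Reeb orbits of $\lambda$, and each has period $\pi$.
\end{lemma}

\begin{proof} The form $d\lambda$ vanishes nowhere. By Lemma \ref{lem:pullback}, $\ev$ is a submersion whose fibers are tangent to the kernel of $d\lambda$. Since $B$ is compact and connected and $S^2$ is simply connected, $\ev$ is a fiber bundle with connected fibers. Each fiber is therefore a closed Reeb orbit. By Stokes' theorem, these orbits have a common period $\ell$.

\vspace{3pt}

It follows that $\lambda/\ell$ is a connection form on a principal $\R/\Z$-bundle, with curvature $-\omega/\ell$. The total space $B$ is diffeomorphic to $\RP^3$, so the Euler number is $\pm 2$. By (\ref{eq:total_area}) we obtain $2\pi/\ell = 2$.
\end{proof}

\begin{lemma}[Reconstruction] \label{lem:reconstruct} If $\phi$ and $\psi$ are Lagrangian involutions with $g_\phi = g_\psi$, then $\phi = \psi$.
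\end{lemma}

\begin{proof} Extend the map $\ev$ associated to $\phi$ over the disk bundle bounded by $B$, by setting
\[
F(x,\zeta v) = f^v(\zeta) \qquad\text{for $v$ in $B_x$ and $\zeta$ in $\DD$.}
\]
The map $F$ is smooth and holomorphic on each fiber. In a holomorphic coordinate, let $r(x)$ be the radius of $B_x$ and let $\Gamma = -2\,\partial_x\log r$ be the Christoffel symbol of $g_\phi$. The Reeb flow of $\lambda$ is given by
\[
\dot x = iv \qquad\text{and}\qquad \dot v = -i\Gamma v^2.
\]
By Lemma \ref{lem:zoll}, $F$ is constant along this flow. Substituting $\bar v = r^2/v$, we find that
\begin{equation} \label{eq:transport}
r^2\,\partial_{\bar x}F = v^2\big(\partial_xF - \Gamma v\,\partial_vF\big)
\end{equation}
along $B$. On each fiber disk, both sides are holomorphic sections of $F^*T\CP^1$. Hence (\ref{eq:transport}) holds on the whole disk bundle. Expand $F = \sum a_k(x)v^k$ near the zero section, so that $a_0 = x$ and $a_1 = 1$. Then (\ref{eq:transport}) yields
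\begin{equation} \label{eq:recursion}
r^2\,\partial_{\bar x}a_k = \partial_xa_{k-2} - (k-2)\Gamma a_{k-2} \qquad\text{for } k \ge 2.
\end{equation}

Let $\tilde F$ be the corresponding map for $\psi$. Its coefficients $\tilde a_k$ satisfy the same equations, since $r$ and $\Gamma$ depend only on the metric. Suppose that $k \ge 2$ and that the two expansions agree below order $k$ on every fiber. Then $a_k - \tilde a_k$ defines a global section of
\[
T\CP^1 \otimes (T^*\CP^1)^{\otimes k}.
\]
This section is holomorphic by (\ref{eq:recursion}). The bundle has degree $2-2k < 0$, so the section vanishes. By induction and analytic continuation, $F = \tilde F$. The involution is determined by $F|_B$ through (\ref{eq:ev}), so $\phi = \psi$.
\end{proof}

We can now assemble the main result of this section.

\begin{proof}[Proof of Theorem \ref{thm:metric}] By Lemma \ref{lem:zoll}, all geodesics of $g_\phi/4$ are closed with least period $\pi$. Thus $g_\phi$ is Zoll with geodesics of length $2\pi$. The geodesic given by the fiber $\ev^{-1}(y)$ consists of the centers of those $\phi$-disks whose boundary passes through $y$. These are the curves in Theorem \ref{thm:LM}(b), so $g_\phi$ is the docile Zoll metric of $N_\phi$.

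\vspace{3pt}

Injectivity is Lemma \ref{lem:reconstruct}, and the claim about paths follows from (\ref{eq:metric}) and Lemma \ref{lem:smooth}. Finally, let $h$ be conformal and let $f$ be a $\phi$-disk. Then $h(f(\zeta))$ or $h(f(\bar\zeta))$ is an $h\phi h^{-1}$-disk, according to the orientation of $h$. It follows that $g_{h\phi h^{-1}} = h_*g_\phi$.
\end{proof}

\section{Applications} \label{sec:applications}

It remains to deduce the theorems of the introduction. In the notation used there,
\[
g_\mu = g_{\phi_\mu} \qquad\text{for $\mu$ in $\cD$.}
\]

\subsection{Parametrization And Contractibility} The first two results follow directly from Proposition \ref{prop:self}, Lemma \ref{lem:section} and Theorem \ref{thm:metric}.

\begin{proof}[Proof of Theorem \ref{thm:intro_param}] By Proposition \ref{prop:self} and Theorem \ref{thm:metric}, each $g_\mu$ is a docile Zoll metric with geodesics of length $2\pi$. The same two results show that $\mu \mapsto g_\mu$ commutes with conformal maps and preserves smoothness of paths.

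\vspace{3pt}

Conversely, let $g$ be docile. By Lemma \ref{lem:graph} and Theorem \ref{thm:metric}, it agrees up to isometry and scale with $g_\phi$ for some $\phi$ in $\cL$. By Lemma \ref{lem:section}, this metric is $g_\mu$ for $\mu = s(\phi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro_contractible}] By Lemma \ref{lem:graph}, the space in question is $\cL$. Consider the map
\[
[0,1] \times \cL \to \cL \qquad\text{given by}\qquad (t,\phi) \mapsto \phi_{(1-t)\sigma + t\,s(\phi)}.
\]
It is continuous by Proposition \ref{prop:self}(c) and Lemma \ref{lem:section}. It is constant at $t = 0$ and is the identity at $t = 1$.
\end{proof}

\subsection{Deformations With Symmetry} Next we pass from involutions to metrics, keeping track of isometries.

\begin{proof}[Proof of Theorem \ref{thm:intro_connected}] After rescaling and applying a diffeomorphism, we may assume that $g = g_\phi$ for some $\phi$ in $\cL$. The isometry group $G$ of $g$ is a compact group of conformal maps of $S^2$, so it is conjugate in the conformal group to a subgroup of $O(3)$. By the equivariance in Theorem \ref{thm:metric}, we may assume that $G \subset O(3)$.

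\vspace{3pt}

For each $h$ in $G$ we have $g_{h\phi h^{-1}} = h_*g_\phi = g_\phi$. By Lemma \ref{lem:reconstruct}, $h$ commutes with $\phi$. The densities
\[
\mu_t = (1-t)\sigma + t\,s(\phi) \qquad\text{for } t \in [0,1]
\]
are therefore $G$-invariant as measures. By Theorem \ref{thm:intro_param}, the metrics $g_t = g_{\mu_t}$ form a smooth path of $G$-invariant docile Zoll metrics. They lie in the standard conformal class and have geodesics of length $2\pi$. The metric $g_0$ is round since $\phi_\sigma$ is the antipodal map, and $g_1 = g$ by Lemma \ref{lem:section}.
\end{proof}

\subsection{Docile Metrics With Large Curvature} Finally, we evaluate (\ref{eq:metric}) on a family of rotationally symmetric examples.

\begin{proof}[Proof of Theorem \ref{thm:intro_curvature}] Choose a smooth, even, compactly supported function $\chi$ on $\R$ such that
\[
|\chi'| < 1, \qquad \chi(0) = 0 \qquad\text{and}\qquad \chi''(0) = \kappa - 1.
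\]
The map $H(z) = z \cdot e^{\chi(\log|z|)}$ extends to a diffeomorphism of $\CP^1$ that commutes with rotations about the origin. Let $\phi = H\phi_\sigma H^{-1}$, which is an involution without fixed points. Away from the poles, its graph is parametrized by
\[
z = e^{m + \chi(m) + i\theta} \qquad\text{and}\qquad w = -e^{-m + \chi(m) + i\theta}.
\]
The ratio $z/w$ is real on the graph, and so is $zw/(z-w)^2$. Therefore
\[
\Theta = \frac{zw}{(z-w)^2} \cdot \frac{dz}{z} \wedge \frac{dw}{w} = \frac{zw}{(z-w)^2} \cdot 2i\,dm \wedge d\theta
\]
is purely imaginary there. Thus $\phi$ is in $\cL$, and $g_\phi$ is rotationally symmetric by Theorem \ref{thm:metric}.

\vspace{3pt}

We now find the $\phi$-disks centered near the origin. For $0 \le \rho < 1$, set
\[
b_\rho(\zeta) = \frac{\rho + \zeta}{1 - \rho\zeta}.
\]
On the unit circle, $b_\rho(-\zeta)$ is the antipode of $b_\rho(\zeta)$. Hence $\chi(\log|b_\rho|)$ is an even function of $\zeta$ there. It is the boundary value of the real part of a unique even holomorphic function $E_\rho$ with $E_\rho(0)$ real. Let
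\[
f = e^{E_\rho} \cdot b_\rho.
\]
Since $E_\rho$ is even and $b_\rho$ is injective, $f(\zeta) \neq f(-\zeta)$ for $\zeta \neq 0$. On the unit circle we have $f = H(e^{i\Im E_\rho}\,b_\rho)$. The antipodal map commutes with rotations about the origin, so $f(-\zeta) = \phi(f(\zeta))$ there. Thus $f$ is a $\phi$-disk, with
\[
f(0) = \rho\,e^{E_\rho(0)} \qquad\text{and}\qquad f'(0) = (1+\rho^2)\,e^{E_\rho(0)}.
\]
Since $\log|b_\rho(e^{i\theta})| = 2\rho\cos\theta + O(\rho^3)$, the mean value property gives
\[
E_\rho(0) = \chi''(0)\rho^2 + O(\rho^4) = (\kappa-1)\rho^2 + O(\rho^4).
\]
Writing $x = f(0)$, we obtain $|f'(0)| = 1 + \kappa|x|^2 + O(|x|^4)$. By (\ref{eq:metric}) and rotational symmetry,
\[
g_\phi = \frac{4\,|dx|^2}{\big(1 + \kappa|x|^2 + O(|x|^4)\big)^2} \qquad\text{near } x = 0.
\]
This smooth metric has Gauss curvature $\kappa$ at the origin.
\end{proof}

\end{document}
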